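\documentclass[11pt,onecolumn]{article}

\usepackage{amsmath,amsthm,amssymb,amsfonts}
\usepackage[linesnumbered,ruled,vlined]{algorithm2e}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\eps}{\varepsilon}
\newcommand{\bE}{{\mathbb E}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\opt}{\mathrm{OPT}}

\begin{document}

\title{Dependent rounding with bundle-correlated clocks, and submodular welfare with demand queries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We give a new rounding algorithm for fractional allocations of bundles. Its input is a distribution over bundles for each bidder, in which every item is requested at most once in expectation. Its output is a random allocation in which every bidder with a monotone submodular valuation keeps, in expectation, at least a fraction
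$$
\alpha = 1 - \tfrac12 \bigl( \ee^{-1/2} + \ee^{-5/2} \bigr) = 0.65569\ldots
$$
of its fractional value. The algorithm never looks at the valuations.

The rounding is a race among correlated Exponential clocks, adapted from a dependent-rounding scheme of Harris (2024). A random half of the bidders set their clocks from a single sampled bundle. At a fixed deadline the race stops, and the other half compete for the remaining items with independent clocks.

As a result, we obtain a $0.6556$-approximation for the Submodular Welfare problem with demand queries, and the same lower bound on the integrality gap of its configuration LP. The best previous bound, due to Feige \& Vondr\'ak (2006), was $1 - 1/\ee + \eps \approx 0.6321$, with $\eps$ on the order of $10^{-5}$.
\end{abstract}

\section{Introduction}
A standard way to allocate indivisible items is to solve a linear program which gives each bidder a probability distribution over bundles, and then to round it. The rounding must respect a hard constraint: no item can have two owners. Subject to this, we would like the set $A_i$ given to bidder $i$ to be worth nearly as much as a bundle $S_i$ drawn from its distribution.

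There are two classical methods. In \emph{bundle sampling}, every bidder draws a bundle, and each contested item goes to one of the bidders who drew it. In \emph{independent rounding}, the bundles are forgotten, and each item picks an owner according to the marginal probabilities. For a monotone submodular valuation $f_i$, both methods guarantee\footnote{We write $\ee = 2.718\ldots$ for the base of the natural logarithm.}
\begin{equation}
\label{eq:old}
\bE[ f_i(A_i) ] \geq (1 - 1/\ee) \cdot \bE[ f_i(S_i) ].
\end{equation}
They lose this factor for different reasons. Bundle sampling loses it because different bidders collide, and leave other items unclaimed. Independent rounding loses it because a bidder may receive several items that substitute for one another.

To avoid the second loss, substitutes should be \emph{negatively correlated}. Harris \cite{harris} showed how to get strong negative correlation while still assigning every item. In his scheme, one side of a bipartite graph generates correlated Exponential clocks from a shared sequence of random trials, and each node on the other side selects its earliest clock. He used this to schedule jobs on unrelated machines.

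Here we adapt these clocks to bundles, and use them to raise the constant in Eq.~(\ref{eq:old}) to $0.6556$. This yields the first improvement in twenty years, to our knowledge, for the \emph{Submodular Welfare problem with demand queries}.

\subsection{Definitions and results for the bundle-rounding setting}
There are $n$ bidders and $m$ items, indexed by $[n]$ and $[m]$. A \emph{bundle} is a subset of $[m]$, possibly empty. A \emph{fractional allocation} $\vec x$ consists of a probability distribution $x_i = (x_{i,S} : S \subseteq [m])$ for each bidder $i$, such that the marginals $y_{ij} = \sum_{S \ni j} x_{i,S}$ satisfy
$$
\sum_{i} y_{ij} \leq 1 \qquad \text{for every item $j$.}
$$

Our algorithm \textsc{TwoRace}, developed in Sections~\ref{sec:clocks} and~\ref{sec:round}, has two stages. In the first stage, each bidder independently becomes \emph{active} or \emph{idle}, with probability $1/2$ each. An active bidder $i$ draws a bundle $S_i$ from $x_i$. The guarantees of the algorithm can be stated without any reference to valuations.

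\begin{theorem}
\label{thm:round}
For any fractional allocation $\vec x$, the algorithm \textsc{TwoRace} returns sets $A_1, \dots, A_n$ with the following properties:
\begin{itemize}
\item[(A1)] The sets $A_i$ are pairwise disjoint.
\item[(A2)] If bidder $i$ is active, then $A_i \subseteq S_i$. For every bundle $S$ with $x_{i,S} > 0$ and every $j \in S$,
$$
\Pr( j \in A_i \mid i \text{ is active},\ S_i = S ) \geq 2 (1 - \ee^{-1/2}).
$$
\item[(A3)] If bidder $i$ is idle then, conditional on the outcome of the first stage, $A_i$ contains the items independently, with probabilities $z_{ij}$ determined by that outcome. For every $j$ with $y_{ij} > 0$,
$$
\bE \bigl[ 1 - (1 - z_{ij})^{1/y_{ij}} \mid i \text{ is idle} \bigr] \geq \ee^{-1/2} (1 - \ee^{-2}).
$$
\end{itemize}
\end{theorem}

A \emph{valuation} is a function $f : 2^{[m]} \to \mathbb R_{\geq 0}$ with $f(\emptyset) = 0$. We write $f(j \mid A) = f(A \cup \{j\}) - f(A)$. The valuation is \emph{monotone} if this quantity is always nonnegative, and \emph{submodular} if $f(j \mid A) \geq f(j \mid B)$ whenever $A \subseteq B$ and $j \notin B$. For such valuations, the quantity in (A3) turns out to measure the share of item $j$'s value that the bidder keeps. This leads to our main result.

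\begin{theorem}
\label{thm:value}
For any fractional allocation $\vec x$, any bidder $i$, and any monotone submodular valuation $f$, the output of \textsc{TwoRace} satisfies
$$
\bE[ f(A_i) ] \geq \alpha \sum_S x_{i,S} f(S) \qquad \text{for $\alpha := 1 - \tfrac12 ( \ee^{-1/2} + \ee^{-5/2} ) = 0.65569\ldots$}
$$
\end{theorem}

The guarantee holds for each bidder separately, and makes no assumption on the size or balance of the marginals $y_{ij}$.

\subsection{Submodular welfare with demand queries}
In this problem each bidder $i$ has a monotone submodular valuation $f_i$, and we seek disjoint sets $A_1, \dots, A_n$ maximizing the welfare $\sum_i f_i(A_i)$. We denote the optimum by $\opt$. The valuations are accessed through oracles. A \emph{value query} returns $f_i(S)$ for a given $S$. A \emph{demand query} specifies prices $p_1, \dots, p_m$ and returns a bundle maximizing $f_i(S) - \sum_{j \in S} p_j$.

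With value queries alone, the problem is well understood. The greedy algorithm has ratio $1/2$ \cite{lln}, the continuous greedy algorithm has ratio $1 - 1/\ee$ \cite{vondrak}, and the latter is optimal \cite{klmm,msv}. With demand queries one can solve the configuration LP, and Dobzinski \& Schapira \cite{ds} rounded it with ratio $1 - 1/\ee$. The same ratio holds for the wider class of fractionally subadditive valuations \cite{feige}, and it is optimal for that class \cite{dns}.

Feige \& Vondr\'ak \cite{fv06,fv10} discovered that submodular valuations with demand queries are different. They obtained ratio $1 - 1/\ee + \eps$, where $\eps$ is on the order of $10^{-5}$. They also gave instances where the LP has integrality gap about $0.782$. In the same direction, it is NP-hard to beat $15/16$ \cite{cg}, and beating $1 - 1/(2\ee) \approx 0.816$ requires exponential communication \cite{dv}. It has remained open whether demand queries allow more than a minute gain over $1 - 1/\ee$. We show that they do.

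\begin{theorem}
\label{thm:main}
There is a randomized polynomial-time algorithm for Submodular Welfare, using demand and value queries, whose expected welfare is at least $0.6556 \cdot \opt$.

Moreover, every instance has an allocation whose welfare is at least $\alpha$ times the optimum of the configuration LP.
\end{theorem}

This raises the margin over $1 - 1/\ee$ from about $10^{-5}$ to more than $0.023$. We do not determine the optimal ratio, which now lies between $0.6556$ and $1 - 1/(2\ee)$.

Several of our tools come from earlier work. The clocks are those of \cite{harris}, with bundles in place of single edges. That construction builds on Im \& Shadloo \cite{is}, and ultimately on the fair contention resolution of \cite{fv06}. Other clock generators have since been used for scheduling and online allocation \cite{hlrv,hpyz}. The way we discard clocks is the exponential attenuation used by Lee \& Singla \cite{ls}. Splitting the bidders into two groups already appears in \cite{fv06,fv10}, where it is combined with the sampling of several bundles per bidder. Finally, Lemma~\ref{lem:product} extends an argument of Calinescu, Chekuri, P\'al \& Vondr\'ak \cite{ccpv}.

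A direct extension of the clocks of \cite{harris} to bundles gives only $1 - 1/\ee$, as we show in Section~\ref{sec:tight}. Our improvement comes from two further ideas.

First, we stop the race after one trial, and give the remaining items only to the bidders who sat that trial out. Suppose that all marginals are tiny. An active bidder faces half of the usual contention, so it keeps a fraction $2(1 - \ee^{-1/2}) \approx 0.787$ of its bundle. An item survives the first stage with probability $\ee^{-1/2}$. It is then shared among half of the bidders, so independent rounding runs at twice its usual rate. An idle bidder thus gets a fraction $\ee^{-1/2}(1 - \ee^{-2}) \approx 0.524$ of its value. The average of these two numbers is $\alpha$.

Second, we show that this calculation survives for arbitrary marginals. The difficulty is that the total demand of the idle bidders fluctuates from item to item, with correlations that we cannot control. We handle this with a lower bound on the value of a product distribution that is \emph{a sum of separate terms for the items}. Correlations between items then play no role. It remains to control the fluctuations at a single item, which we do by damping the clocks of bidders with large marginals.

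\section{Exponential clocks correlated through bundles}
\label{sec:clocks}
We begin with a single bidder, and drop its index. So $x$ is a distribution on bundles with marginals $y_j$. The bidder produces a clock $T_j$ for each item. Only the period up to the deadline $1/2$ matters, and we write $T_j = \infty$ for a clock that has not rung by then.

\begin{algorithm}[H]
\caption{$\textsc{BundleClocks}(x)$}
Set $T_j = \infty$ for all items $j$ \\
Declare the bidder \emph{active} or \emph{idle}, each with probability $1/2$ \\
\If{the bidder is active}{
Draw a bundle $S$ from $x$ \\
\For{each $j \in S$, independently}{
Draw $t$ uniformly from $[0,1/2]$ \\
With probability $\ee^{-y_j t}$, set $T_j = t$
}
}
\Return the status of the bidder and the vector $T$
\end{algorithm}

If all bundles have at most one item, then $T$ is distributed as the first trial of the generator of \cite{harris}, with parameters $\rho_j = 1 - \ee^{-y_j/2}$ and with clock $j$ rescaled to have rate $y_j$. In general, two items that never share a bundle can never both ring, which is the strongest possible negative correlation. Items in a common bundle may be positively correlated. So, unlike in \cite{harris}, the clocks need not be negatively associated.

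\begin{proposition}
\label{prop:marginal}
For any item $j$ and any $t \in [0,1/2]$, we have $\Pr(T_j > t) = \ee^{-y_j t}$. Furthermore,
$$
\Pr( \text{the bidder is idle} \mid T_j = \infty ) = \tfrac12 \ee^{y_j/2}.
$$
\end{proposition}
\begin{proof}
With probability $y_j/2$, the bidder is active and $j \in S$. Hence
$$
\Pr(T_j \leq t) = \frac{y_j}{2} \int_0^t 2 \ee^{-y_j s} \dd s = 1 - \ee^{-y_j t}.
$$
In particular $\Pr(T_j = \infty) = \ee^{-y_j/2}$. An idle bidder always has $T_j = \infty$, which gives the second claim.
\end{proof}

In the second stage, an idle bidder with marginal $y$ will compete at the \emph{damped rate}
$$
r(y) := \frac{y}{1 + 3y/2}.
$$
On an item where its clock has not rung, a bidder therefore contributes either $r(y_j)$ or nothing to the second race. The damping is chosen so that the relevant exponential moment of this contribution is at most that of the constant $y_j/2$.

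\begin{lemma}
\label{lem:mgf}
Let $I$ be the indicator that the bidder is idle. For any item $j$,
$$
\bE \bigl[ \ee^{4 r(y_j) I} \mid T_j = \infty \bigr] \leq \ee^{2 y_j}.
$$
\end{lemma}
\begin{proof}
Write $y = y_j$. We first claim that $4 r(y) \leq \log(1 + 4y + 2y^2)$. Both sides vanish at $y = 0$, and their derivatives are respectively
$$
\frac{4}{(1 + 3y/2)^2} \qquad \text{and} \qquad \frac{4(1+y)}{1 + 4y + 2y^2}.
$$
The claim follows since $(1+y)(1 + 3y/2)^2 = 1 + 4y + \tfrac{21}{4} y^2 + \tfrac94 y^3 \geq 1 + 4y + 2y^2$.

Now Proposition~\ref{prop:marginal} gives
$$
\bE \bigl[ \ee^{4 r(y) I} \mid T_j = \infty \bigr] = 1 + \tfrac12 \ee^{y/2} \bigl( \ee^{4 r(y)} - 1 \bigr) \leq 1 + 2 y \, \ee^{y/2} (1 + y/2).
$$
Since $1 + y/2 \leq \ee^{y/2}$ and $y \leq \sinh y$, this is at most $1 + 2 \ee^{y} \sinh y = \ee^{2y}$.
\end{proof}

\section{The two-stage rounding algorithm}
\label{sec:round}
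Each item now runs up to two races. The first uses the correlated clocks of Section~\ref{sec:clocks}. If none of them rings, the item runs a second race with fresh clocks, open only to idle bidders.

\begin{algorithm}[H]
\caption{$\textsc{TwoRace}(\vec x)$}
\For{each bidder $i$, independently}{
Call $\textsc{BundleClocks}(x_i)$ to get its status and its clocks $(T_{ij} : j \in [m])$
}
\For{each item $j$ with $\min_i T_{ij} < \infty$}{
Give $j$ to the bidder $i$ minimizing $T_{ij}$
}
\For{each remaining item $j$}{
For each idle bidder $i$ with $y_{ij} > 0$, draw an independent Exponential variable $T'_{ij}$ with rate $r(y_{ij})$ \\
Give $j$ to the bidder $i$ minimizing $T'_{ij}$, if there is any such bidder
}
\Return the sets $A_1, \dots, A_n$ of items given to the bidders
\end{algorithm}

The first two loops form the first stage, and the last loop is the second stage. Ties have probability zero. Property (A1) is immediate.

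\begin{proposition}
Property (A2) holds.
\end{proposition}
\begin{proof}
An active bidder has finite clocks only on its bundle, and takes no part in the second stage. So $A_i \subseteq S_i$.

Condition on $i$ being active with $S_i = S$, and let $j \in S$. The clock $T_{ij}$ has density $2 \ee^{-y_{ij} t}$ on $[0,1/2]$. The clocks $T_{kj}$ for $k \neq i$ are independent of it and of each other, and they are unaffected by the conditioning. By Proposition~\ref{prop:marginal}, bidder $i$ wins $j$ with probability
\[
\int_0^{1/2} 2 \ee^{-y_{ij} t} \prod_{k \neq i} \ee^{-y_{kj} t} \dd t \geq \int_0^{1/2} 2 \ee^{-t} \dd t = 2 (1 - \ee^{-1/2}). \qedhere
\]
\end{proof}

For (A3) we need the following inequality in one variable. Its proof is elementary, and appears in Appendix~\ref{app:ineq}.

\begin{lemma}
\label{lem:ineq}
For $y \in (0,1]$ and $r = r(y)$, we have
$$
1 - \exp \bigl( 2 - 2y + 2r - 4 \sqrt{r/y} \bigr) \geq \ee^{-y/2} (1 - \ee^{-2}).
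$$
\end{lemma}

We will also use the standard bound
\begin{equation}
\label{eq:log}
\log(1 + u) \geq \frac{2u}{2+u} \qquad \text{for $u \geq 0$.}
\end{equation}

\begin{proposition}
Property (A3) holds.
\end{proposition}
\begin{proof}
Throughout, we condition on bidder $i$ being idle. This does not affect the other bidders. Given the outcome of the first stage, the second-stage races for different items use independent clocks. So $A_i$ contains the items independently.

Fix an item $j$ with $y := y_{ij} > 0$, and write $r = r(y)$. Let $I_k$ be the indicator that bidder $k$ is idle, and define
$$
D = \sum_{k \neq i} r(y_{kj}) I_k.
$$
Let $\mathcal E$ be the event that $T_{kj} = \infty$ for all $k \neq i$. If $\mathcal E$ fails, then $z_{ij} = 0$. If it holds, then $j$ reaches the second stage, and $z_{ij} = r/(r + D)$. Since $\sum_{k \neq i} y_{kj} \leq 1 - y$, Proposition~\ref{prop:marginal} gives
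\begin{equation}
\label{eq:avail}
\Pr(\mathcal E) \geq \ee^{-(1-y)/2}.
\end{equation}

The event $\mathcal E$ is an intersection of separate events for the bidders $k \neq i$. So these bidders remain independent conditional on $\mathcal E$, and Lemma~\ref{lem:mgf} gives
\begin{equation}
\label{eq:moment}
\bE[ \ee^{4D} \mid \mathcal E ] \leq \prod_{k \neq i} \ee^{2 y_{kj}} \leq \ee^{2 - 2y}.
\end{equation}

Next, we claim that on the event $\mathcal E$,
\begin{equation}
\label{eq:pointwise}
(1 - z_{ij})^{1/y} \leq \exp \bigl( 4D + 2r - 4 \sqrt{r/y} \bigr).
\end{equation}
If $D = 0$, then the left side is zero. Otherwise, Eq.~(\ref{eq:log}) and the AM--GM inequality show that
$$
-\log \bigl( (1 - z_{ij})^{1/y} \bigr) = \frac{\log(1 + r/D)}{y} \geq \frac{r/y}{D + r/2} \geq 4 \sqrt{r/y} - 4 (D + r/2),
$$
which is the claim.

Combining Eqs.~(\ref{eq:moment}) and~(\ref{eq:pointwise}) with Lemma~\ref{lem:ineq}, we get
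$$
\bE \bigl[ 1 - (1 - z_{ij})^{1/y} \mid \mathcal E \bigr] \geq 1 - \exp \bigl( 2 - 2y + 2r - 4 \sqrt{r/y} \bigr) \geq \ee^{-y/2} (1 - \ee^{-2}).
$$
Multiplying by Eq.~(\ref{eq:avail}) gives the bound $\ee^{-1/2}(1 - \ee^{-2})$, as required.
\end{proof}

This completes the proof of Theorem~\ref{thm:round}.

\section{Allocating items to maximize submodular welfare}
The algorithm for Theorem~\ref{thm:main} has two steps:
\begin{itemize}
\item Solve the configuration LP, obtaining a fractional allocation $\vec x$.
\item Run $\textsc{TwoRace}(\vec x)$, and give bidder $i$ the set $A_i$.
\end{itemize}
Only the first step queries the valuations.

\subsection{The configuration LP}
The relaxation is
\begin{align*}
\text{maximize} \qquad & \sum_{i} \sum_{S} x_{i,S} f_i(S) \\
\text{subject to} \qquad & \sum_S x_{i,S} = 1 && \text{for all bidders $i$} \\
& \sum_i \sum_{S \ni j} x_{i,S} \leq 1 && \text{for all items $j$} \\
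& x_{i,S} \geq 0 && \text{for all $i, S$}
\end{align*}
Its feasible points are exactly the fractional allocations, and its optimum is at least $\opt$. It has exponentially many variables, but demand queries give a separation oracle for its dual. We quote the following standard result, with the usual convention that values are rationals of polynomial bit-length.

\begin{theorem}[\cite{ns,bn}]
\label{thm:lp}
An optimal solution of the configuration LP with polynomially many nonzero variables can be found in polynomial time, using demand and value queries.
\end{theorem}

\subsection{Focusing on a single bidder}
We now fix a bidder $i$ and a monotone submodular valuation $f$, and write $x, y_j, z_j, A$ for $x_i, y_{ij}, z_{ij}, A_i$. Let $S$ denote a random bundle drawn from $x$, and set $V = \bE[f(S)]$. We may ignore items with $y_j = 0$, as the bidder never receives them.

Our first step is to divide $V$ among the items. For a bundle $B$ and an item $j$, define
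$$
\Delta_j(B) = \begin{cases} f \bigl( j \mid B \cap [j-1] \bigr) & \text{if $j \in B$} \\ 0 & \text{otherwise} \end{cases}
\qquad \text{and} \qquad c_j = \bE[ \Delta_j(S) ].
$$

\begin{observation}
\label{obs:shares}
All terms $\Delta_j(B)$ and $c_j$ are nonnegative, and $\sum_j c_j = V$. For any sets $B$ and $J$,
$$
f(B \cap J) \geq \sum_{j \in J} \Delta_j(B), \qquad \text{and hence} \qquad \bE[ f(S \cap J) ] \geq \sum_{j \in J} c_j.
$$
\end{observation}
\begin{proof}
Nonnegativity follows from monotonicity. The sum $\sum_j \Delta_j(B)$ telescopes to $f(B)$, so $\sum_j c_j = V$. Similarly $f(B \cap J) = \sum_{j \in B \cap J} f(j \mid B \cap J \cap [j-1])$, and each summand is at least $\Delta_j(B)$ by submodularity.
\end{proof}

The next lemma expresses the value of \emph{any} product distribution in terms of the same shares $c_j$. When $z_j = 1 - \ee^{-b y_j}$ for a common value $b$, it gives the bound $(1 - \ee^{-b}) V$, which follows from the Poisson-process argument of \cite{ccpv}. We need a different value of $b$ for each item. To get it, we switch the items on at different times, so that their processes all \emph{finish} together.

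\begin{lemma}
\label{lem:product}
Let $z \in [0,1]^m$, and let $R$ contain each item $j$ independently with probability $z_j$. Then
$$
\bE[ f(R) ] \geq \sum_j c_j \bigl( 1 - (1 - z_j)^{1/y_j} \bigr).
$$
\end{lemma}
\begin{proof}
Both sides are continuous in $z$, so we may assume that $z_j < 1$ for all $j$. Define $b_j \geq 0$ by $z_j = 1 - \ee^{-b_j y_j}$, and let $b = \max_j b_j$. For $t \in [0,b]$, define
$$
J_t = \{ j : b_j > t \}, \qquad z_j(t) = 1 - \ee^{-y_j \max\{0, b_j - t\}}.
$$
Let $R_t$ contain each item $j$ independently with probability $z_j(t)$, and let $v(t) = \bE[f(R_t)]$. Thus $v(0) = \bE[f(R)]$ and $v(b) = 0$.

The function $v$ is continuous, and it is continuously differentiable between consecutive values $b_j$. At such a point $t$, we have $z_j'(t) = -y_j (1 - z_j(t))$ for $j \in J_t$, and $z_j'(t) = 0$ otherwise. The expectation $v(t)$ is multilinear in the probabilities $z_j(t)$. Its partial derivative in the $j$th of them, multiplied by $1 - z_j(t)$, equals $\bE[ f(j \mid R_t) ]$. Taking $S$ independent of $R_t$, we obtain
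$$
-v'(t) = \sum_{j \in J_t} y_j \, \bE[ f(j \mid R_t) ] = \bE \Bigl[ \sum_{j \in S \cap J_t} f(j \mid R_t) \Bigr].
$$
By submodularity and then monotonicity,
$$
\sum_{j \in S \cap J_t} f(j \mid R_t) \geq f \bigl( R_t \cup (S \cap J_t) \bigr) - f(R_t) \geq f(S \cap J_t) - f(R_t).
$$
With Observation~\ref{obs:shares}, this gives $-v'(t) \geq \sum_{j \in J_t} c_j - v(t)$. Equivalently,
$$
-\frac{\mathrm d}{\mathrm dt} \bigl( \ee^{-t} v(t) \bigr) \geq \ee^{-t} \sum_{j \in J_t} c_j.
$$
Integrating over $[0,b]$ yields
$$
v(0) \geq \sum_j c_j \int_0^{b_j} \ee^{-t} \dd t = \sum_j c_j (1 - \ee^{-b_j}).
$$
Finally, $\ee^{-b_j} = (1 - z_j)^{1/y_j}$.
\end{proof}

\section{Determining the approximation ratio}
We bound the value of the bidder separately for its two possible statuses, and then take the average. In both cases the lower bound is a sum over items, so we only need information about one item at a time.

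\subsection{Active and idle bidders}

\begin{proposition}
\label{prop:active}
We have $\bE[ f(A) \mid i \text{ is active} ] \geq 2(1 - \ee^{-1/2}) V$.
\end{proposition}
\begin{proof}
Condition on $i$ being active with bundle $S_i = B$. Since $A \subseteq B$, Observation~\ref{obs:shares} gives $f(A) \geq \sum_{j \in A} \Delta_j(B)$. By (A2), the conditional expectation of this sum is at least
$$
2(1 - \ee^{-1/2}) \sum_{j \in B} \Delta_j(B) = 2(1 - \ee^{-1/2}) f(B).
$$
Now average over $B$, which has distribution $x$.
\end{proof}

\begin{proposition}
\label{prop:idle}
We have $\bE[ f(A) \mid i \text{ is idle} ] \geq \ee^{-1/2}(1 - \ee^{-2}) V$.
\end{proposition}
\begin{proof}
Condition on an outcome of the first stage in which $i$ is idle. By (A3), the set $A$ has a product distribution with probabilities $z_j$, so Lemma~\ref{lem:product} applies to it. The shares $c_j$ do not depend on the outcome. Averaging over outcomes and using the bound in (A3), we get
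\[
\bE[ f(A) \mid i \text{ is idle} ] \geq \sum_j c_j \, \bE \bigl[ 1 - (1 - z_j)^{1/y_j} \mid i \text{ is idle} \bigr] \geq \ee^{-1/2} (1 - \ee^{-2}) \sum_j c_j. \qedhere
\]
\end{proof}

\subsection{Combining the two bounds}

\begin{proof}[Proof of Theorem~\ref{thm:value}]
Each status has probability $1/2$. By Propositions~\ref{prop:active} and~\ref{prop:idle},
\[
\bE[f(A)] \geq \Bigl( 1 - \ee^{-1/2} + \tfrac12 \ee^{-1/2} (1 - \ee^{-2}) \Bigr) V = \alpha V. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Compute an optimal LP solution $\vec x$ by Theorem~\ref{thm:lp}. Summing Theorem~\ref{thm:value} over the bidders shows that $\textsc{TwoRace}(\vec x)$ has expected welfare at least $\alpha$ times the LP optimum. This proves the claim about the LP.

Since $\vec x$ has polynomial support, the rounding uses polynomially many random draws. By making these draws with finite precision, we can sample an allocation in polynomial time whose distribution is within total variation distance $10^{-5}$ of the ideal one. Every allocation has welfare in $[0, \opt]$. So the expected welfare is at least $(\alpha - 10^{-5}) \opt \geq 0.6556 \cdot \opt$.
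\end{proof}

\subsection{Tightness of the analysis}
\label{sec:tight}
We close with an instance on which our analysis is tight. It also explains why we stop the first race early. The items and the fractional solution follow the usual gap examples for the configuration LP \cite{feige,fv10}.

The items are the points of the grid $[n]^n$. An \emph{$i$-line} is a set of $n$ items which agree in all coordinates except the $i$th. Let $f_i(A)$ be the fraction of $i$-lines that meet $A$; this is monotone and submodular. Let $x_i$ be uniform over the $n$ \emph{slices} $\{ u : u_i = a \}$, for $a \in [n]$. Every marginal is then $1/n$, and every bidder has fractional value $1$. A slice of bidder $i$ meets each $i$-line in exactly one item. A slice of any other bidder either contains that line or misses it entirely.

For comparison, consider the \emph{uninterrupted race}, which is the direct extension of \cite{harris} to this instance. Every bidder draws an infinite sequence of independent slices. Each item goes to the bidder who draws it earliest, with ties broken uniformly at random.

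\begin{proposition}
On this instance, \textsc{TwoRace} gives each bidder expected value $\alpha + o(1)$ as $n \to \infty$. Independent rounding and the uninterrupted race both give exactly $1 - (1 - 1/n)^n$.
\end{proposition}
\begin{proof}
Fix a bidder $i$ and an $i$-line $L$. We compute the probability that $A_i$ meets $L$. For independent rounding the claim is clear.

In the uninterrupted race, let $u$ be the item of $L$ in the first slice of $i$. If no other bidder's first slice contains $L$, then $i$ wins $u$. Otherwise, every item of $L$ is settled in the first trial, and $u$ is the only one that $i$ can win. So $A_i$ meets $L$ exactly when $i$ wins $u$. This has probability $\bE[1/(1+N)] = 1 - (1 - 1/n)^n$, where $N$ is Binomial with parameters $n-1$ and $1/n$.

In \textsc{TwoRace}, if $i$ is active then it can win only one item of $L$, and it does so with probability exactly $2(1 - \ee^{-1/2})$. Suppose that $i$ is idle. With probability $1 - o(1)$, there are $n/2 + o(n)$ idle bidders, and then each item that reaches the second stage goes to $i$ with probability $(2 + o(1))/n$. With probability $\ee^{-1/2} + o(1)$, no active bidder's slice contains $L$. In that case all of $L$ reaches the second stage, and $A_i$ meets $L$ with probability $1 - \ee^{-2} + o(1)$. Otherwise, each item of $L$ reaches the second stage with probability at most $1 - \ee^{-1/(2n)} \leq 1/(2n)$, and $A_i$ meets $L$ with probability $o(1)$. Averaging over the two statuses gives $\alpha + o(1)$.
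\end{proof}

\appendix

\section{Proof of Lemma~\ref{lem:ineq}}
\label{app:ineq}
Define $h = 4 \bigl( 1 - \sqrt{r/y} \bigr) - 2(y - r)$, so that the exponent in the lemma is $h - 2$. After multiplying by $\ee^2$ and rearranging, we need to show that
\begin{equation}
\label{eq:goal}
h \leq \log \bigl( 1 + (\ee^2 - 1)(1 - \ee^{-y/2}) \bigr).
\end{equation}
We will bound each side by a rational function of $y$.

For the left side, we have
$$
\sqrt{r/y} = \frac{1}{\sqrt{1 + 3y/2}} \geq \frac{1}{1 + 3y/4}, \qquad 2(y - r) = \frac{6y^2}{2 + 3y}.
$$
It follows that
$$
h \leq \frac{12 y}{4 + 3y} - \frac{6 y^2}{2 + 3y} = 3y \cdot \frac{8 + 4y - 6y^2}{8 + 18y + 9y^2}.
$$

For the right side, we have $\ee^2 - 1 \geq 6.3$. Also $1 - \ee^{-y/2} \geq y/(2+y)$, since $\ee^{y/2} \geq 1 + y/2$. By Eq.~(\ref{eq:log}), the right side of Eq.~(\ref{eq:goal}) is therefore at least
$$
\log \Bigl( 1 + \frac{6.3 \, y}{2 + y} \Bigr) \geq \frac{12.6 \, y}{4 + 8.3 \, y} = 3y \cdot \frac{42}{40 + 83 y}.
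$$

To compare the two bounds, we clear denominators:
$$
42 (8 + 18y + 9y^2) - (40 + 83y)(8 + 4y - 6y^2) = 16 - 68 y + 286 y^2 + 498 y^3.
$$
The quadratic $16 - 68y + 286y^2$ is always positive, because $68^2 < 4 \cdot 16 \cdot 286$. So the whole expression is positive for $y \geq 0$, which proves Eq.~(\ref{eq:goal}). \qed

\end{document}
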